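# Sublinear-Time Quantum Approximation of Max-Cut and General CSPs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Semidefinite programming gives the best known approximation ratios for constraint satisfaction problems (CSPs), such as the ratio 0.878 of Goemans and Williamson for Max-Cut. All previous classical and quantum algorithms that attain this ratio on every graph take at least linear time in the number of vertices, even to estimate the value of the optimum. We show that a quantum algorithm can do better. For every $\epsilon>0$ there is $\delta>0$ such that the Max-Cut value of every simple $n$-vertex graph can be approximated within the Goemans–Williamson ratio minus $\epsilon$ in time $O(n^{1-\delta})$. More generally, for every CSP, the optimum of an instance with $m$ constraints can be approximated within the ratio of the basic SDP relaxation minus $\epsilon$ in time $O(m^{1-\delta})$. We assume nothing about expansion or degrees, and the instance need not be nearly satisfiable. The main tool is an oracle that, after sublinear preprocessing, gives fast access to the entries of an approximate SDP solution.

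## 1 Introduction

Max-Cut asks for a bipartition of a graph that cuts as many edges as possible. Goemans and Williamson [GW95] approximated it within $\alpha_{\rm GW}\approx0.87856$ using a semidefinite program (SDP). Raghavendra [Rag08] showed that the analogous *basic SDP* is optimal for every CSP under the Unique Games Conjecture, of which a proof has been announced [OAI26]. With the ratios understood, it remains to ask how quickly they can be attained.

Classically, nearly linear time suffices [AK07, Ste10], and sampling $O(n)$ constraints first reduces this to $\tilde O(n)$ for $n$ variables. The Goemans–Williamson SDP is also a standard target for quantum algorithms, but those for general graphs stop at $\tilde O(\sqrt{mn})$ [AdW20].

Linear time is needed to write down a cut. It is not obviously needed to estimate the *value* of the best cut. We ask whether the SDP ratio can be reached in time polynomially smaller than $n$.

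**Our contributions.** The answer is yes for quantum algorithms with quantum-readable classical memory (QRAM).

- For every CSP, we approximate the optimum within the basic SDP ratio minus $\epsilon$ in time $O(m^{1-\delta})$ (Thm. 3).
- For every simple graph, we approximate the Max-Cut value within $\alpha_{\rm GW}-\epsilon$ in time $O(n^{1-\delta})$ (Cor. 4).

To our knowledge, no $o(n)$-time algorithm with ratio 0.878 was known even for bounded-degree graphs. Our $\delta$ is very small, and the results are purely asymptotic.

*Our techniques.* A quantum computer can estimate the top eigenvalue of a sparse matrix in time $\tilde O(\sqrt n)$. The SDP, however, needs vectors that are spread over the whole graph. These can be hidden among far more numerous eigenvectors that concentrate on small sets, of every size from constant to nearly linear. We use three ideas to find them.

First, we damp the vertices on which eigenvectors concentrate. Each vertex has a vector built from signed walks, and we keep this vector as a quantum state. Amplitude amplification enlarges short vectors by a factor of about $k$ and long vectors by less. We use this shortfall as the damping factor.

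Second, we need $\Theta(\log n)$ nested rounds of damping, so each round can afford only constant precision. Discarding small singular values would accumulate too much error. We instead move them to a separate, renormalized branch, which preserves an exact operator inequality.

Third, once the top eigenspace has dimension $n^{1-\Omega(1)}$, we search it through a random set of landmark vertices. The signs found on the landmarks determine a global solution that can be decoded locally.

**Related work.** Brandão, França and Kueng [BFK22] solve the Goemans–Williamson SDP of a sparse matrix to constant accuracy in quantum time about $n^{1.5}$. The bound of Apers and de Wolf [AdW20] comes from quantum sparsification. Yuan et al. [YFL+25] obtain larger speedups for Pauli-sparse matrices by relaxing the $n$ diagonal constraints.

In the bounded-degree model, constant time gives exactly the ratio of the basic LP [Yos11]. Known sublinear algorithms that go further concern satisfiable or nearly satisfiable instances. They include bipartiteness testers [GR99, ACL11, FR26], algorithms for expanders [PY23], and Yoshida's tolerant testers [Yos26a] and testers for bounded-width CSPs [Yos26b].

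We use several known techniques. Preprocessed oracles for inner products of walk vectors appear in spectral clustering [GKL+21], and with signed walks in [NP22]. Repeatedly removing vertices on which an eigenvector is large is the approach of Trevisan [Tre12]. Our nested amplification resembles variable-time amplification [Amb12]. Composing constantly many oracles with geometrically growing exponents follows [Yos26b]. Other tools are credited where they are used.

## 2 Preliminaries

Matrices are real, $\|\cdot\|$ is the Euclidean or operator norm, and $\langle A,B\rangle=\operatorname{tr}A^\top B$. In matrix expressions, a scalar stands for that multiple of $I$. We write $1_U$ for the projection onto the coordinates in $U$. The *stack* of matrices with the same column set places them on top of each other. The notation $\tilde O$ hides polylogarithmic factors.

**CSPs.** Let $\Lambda$ be a finite set of nonzero payoff functions $[q]^r\to[0,1]$. An instance $\mathcal I$ has $m$ constraints, and constraint $e$ applies some $P_e\in\Lambda$ to $r$ distinct variables. The maximum total payoff is $\operatorname{opt}(\mathcal I)$.

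The basic SDP has a unit vector $v_0$, vectors $v_{i,c}$ for each variable $i$ and value $c$, and a distribution $\mu_e$ on the assignments to each constraint. It maximizes $\sum_e\mathbb E_{\mu_e}P_e$ subject to
$$\langle v_{i,c},v_{j,c'}\rangle=\mu_e(x_i=c,\,x_j=c'),\qquad\langle v_{i,c},v_0\rangle=\mu_e(x_i=c)\qquad(i,j\in e).$$
Its value is $\operatorname{sdp}(\mathcal I)$, and $\alpha_\Lambda=\inf_{\mathcal I}\operatorname{opt}(\mathcal I)/\operatorname{sdp}(\mathcal I)$. Let $\operatorname{sdp}^+(\mathcal I)$ be the largest SDP value of a subset of the constraints. Payoffs are nonnegative, so
$$\operatorname{opt}\le\operatorname{sdp}\le\operatorname{sdp}^+\le\operatorname{opt}/\alpha_\Lambda .$$
For Max-Cut, both middle terms equal the Goemans–Williamson value.

**The model.** An instance is given by cross-linked incidence lists, which can be queried in superposition. An *occurrence* is a pair in $[m]\times[r]$. Querying it returns the payoff function, the variable, the length of that variable's list, and the position of the occurrence in the list. Querying a variable and a position returns the occurrence.

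A graph is given by its sorted adjacency lists, concatenated into one array, together with their starting positions. Binary search then simulates the queries above, with one constraint per arc.

Algorithms may write to a classical memory and read it in superposition. Time counts classical steps and gates, and a query or memory read is charged logarithmically many gates. We analyze exact gates. Inverse-polynomial gate precision changes the output distribution by $o(1)$.

**Encodings.** A matrix is *encoded at cost $T$* if it is the block of a $T$-gate unitary selected by zero ancillas. Products, transposes and subconvex combinations of encoded matrices are encoded in the usual way. So is the stack of two of them divided by $\sqrt2$.

**Fact 1** ([GSLW19]). *Let $A$ be encoded at cost $T$. Let $f$ be a real polynomial of degree $\rho\ge1$ with $|f|\le1$ on $[-1,1]$.*

1. *If $f(x)=g(x^2)$, then $g(A^\top A)$ is encoded at cost $O(\rho T)$. If $f(x)=xg(x^2)$, then so is $Ag(A^\top A)$.*
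2. *If $A$ is symmetric, then $f(A)/2$ is encoded at cost $O(\rho T)$.*
3. *If $\beta\ge1$ and $\|\beta A\|\le1/2$, then a matrix within $\zeta$ of $\beta A$ is encoded at cost $O(\beta\log(2\beta/\zeta)\,T)$.*

The rotation angles for these circuits can be computed in time polynomial in the degree and the number of bits of precision.

**Sparse matrices.** A *pattern* is a graph on a set $V$ of size $N$. Each vertex is adjacent to itself and has at most $d$ neighbors, which can be listed in polylogarithmic time. Here $d$ is a constant. All costs $T$ are at least $\log N$ and at least the cost of listing neighbors.

**Definition 2.** A symmetric matrix $H$ supported on the pattern is *sampled at cost $T$* if a $T$-gate circuit, given adjacent $u,v$, outputs a number in $[-1,1]$ with mean $dH_{uv}$. A matrix $Y$ is *estimated at cost $T$* if, for each constant $\zeta>0$, an $O_\zeta(T)$-gate circuit, given adjacent $u,v$, outputs $Y_{uv}\pm\zeta$ with probability at least $1-\zeta$.

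The rows of a sampled $H$ have $\ell_1$-norm at most one, and the usual sparse-matrix construction encodes $H$ at cost $O(T)$. Put
$$\operatorname{SDP}(H)=\max\{\langle H,X\rangle:X\succeq0,\ X_{uu}\le1\text{ for all }u\}\in[0,N].$$
We use Nesterov's bound [Nes98]. If $C,X\succeq0$, the matrix $X$ has unit diagonal, and $z$ is the sign vector of a Gaussian with covariance $X$, then $\mathbb E\,z^\top Cz\ge\frac2\pi\langle C,X\rangle$.

**Filters.** For $0\le t_1<t_2\le1$ and $\tau\le1/2$, the *$(t_1,t_2,\tau)$-filter* is the polynomial
$$\chi(x)=\Pr\Big[\operatorname{Bin}\big(\rho,\tfrac{1+x}2\big)\ge\rho\,\tfrac{2+t_1+t_2}4\Big],\qquad\deg\chi:=\rho=\Big\lceil\frac{8\ln(1/\tau)}{(t_2-t_1)^2}\Big\rceil .$$
On $[-1,1]$ it is nondecreasing with values in $[0,1]$. Hoeffding's inequality gives $\chi(t_1)\le\tau$ and $\chi(t_2)\ge1-\tau$. Moreover, $\chi/2^\rho$ is a subconvex combination of products of $\rho$ factors $(1\pm x)/2$.

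Let $A$ be a symmetric contraction, $Q=\chi(A)/2$ and $G\succeq0$. Since $(x-t_2)(\chi(x)^2-\chi(t_2)^2)\ge0$ and $\chi(t_2)\ge1/2$,
$$A-t_2\preceq G\quad\Longrightarrow\quad A-t_2\preceq16\,QGQ.\tag{1}$$

## 3 Main Result and Algorithm

**Theorem 3.** *For every $\Lambda$ and $\epsilon>0$ there are $\delta>0$ and a quantum algorithm that runs in time $O(m^{1-\delta})$ and, with probability at least $0.9$, outputs a number in*
$$[\operatorname{sdp}(\mathcal I)-\epsilon m,\ \operatorname{sdp}^+(\mathcal I)+\epsilon m].$$

A random assignment shows that $\operatorname{opt}=\Omega(m)$. After rescaling $\epsilon$, the theorem therefore gives an $(\alpha_\Lambda-\epsilon)$-approximation of the optimum value.

**Corollary 4.** *For every $\epsilon>0$ there are $\delta>0$ and a quantum algorithm that, with probability at least $2/3$, approximates the Max-Cut value of any simple $n$-vertex graph within $\alpha_{\rm GW}-\epsilon$ in time $O(n^{1-\delta})$.*

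Both results rest on the following oracle. It may violate the diagonal constraints by a constant factor, which an outer loop corrects.

**Theorem 5.** *For all $d$ and $\epsilon\in(0,1/2]$ there are $B,c\ge1$ and $\delta_0>0$ such that the following holds for each fixed $\delta\in(0,\delta_0]$. Let $H$ be sampled at cost $T$. In time $O(N^{1-\delta/3}T)$ and with probability $1-o(1)$, one can build a classical description of a matrix $Y\succeq0$ such that*

1. *$Y_{uu}\le B$ for all $u$, and $\langle H,Y\rangle\ge\operatorname{SDP}(H)-\epsilon N$;*
2. *$Y$ is estimated at cost $N^{c\delta}T$.*

### 3.1 The Algorithm

We describe the oracle of Thm. 5. It builds two candidate matrices $Y_1$ and $Y_2$.

**Parameters.** Let $\theta=\epsilon/10$ and $a=2^{-700}$. Let $\chi$ be the $(\theta/2,\theta,\sqrt{a\theta}/4)$-filter, and set $b=2^{\deg\chi}\cdot8/(\theta\sqrt a)$. Let $k\ge1/\sqrt a$ be a large odd constant and let $h$ be the $(a/2,a,1/k)$-filter. Let $J$ be the smallest even integer with $s:=k^J\ge N^\delta$.

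We write $x\lesssim y$ if $x\le(\log k)^{cJ}y$ for large $N$, where $c$ depends only on $d$ and $\theta$. Finitely many such constants $c$ occur. We choose $k$ after all of them, so that $x\lesssim y$ implies $x\le s^{0.01}y$. In particular, $k$ does not depend on $\delta$.

**Damping.** Define the even polynomial
$$\ell(x)=\frac{\sin(k\arcsin x)}{kx},$$
which satisfies $|\ell|\le1$ on $[-1,1]$. Round $j$ starts with a diagonal matrix $D_j$ and an $N\times N$ matrix $F_\omega$ for each word $\omega\in\{0,1\}^j$. Initially $D_0=F_\emptyset=I$. Let $|\omega|$ be the number of ones in $\omega$, and put
$$H_j=D_jHD_j,\qquad Q_j=\chi(H_j)/2,\qquad\Phi_\omega=F_\omega Q_j,\qquad w_\omega=b^{-j}k^{j-|\omega|}.$$
Split $\Phi_\omega$ according to the size of its singular values:
$$F'_{\omega0}=h(\Phi_\omega\Phi_\omega^\top)\Phi_\omega,\qquad F'_{\omega1}=a^{-1/2}\big(I-h(\Phi_\omega\Phi_\omega^\top)\big)\Phi_\omega .$$
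Let $Z'_j$ be the stack of the matrices $(w_\upsilon/k)F'_\upsilon$ over $\upsilon\in\{0,1\}^{j+1}$. The round ends with
$$L_j=\operatorname{diag}\big(\ell(\|Z_j'e_u\|)\big)_{u\in V},\qquad F_\upsilon=F'_\upsilon L_j,\qquad D_{j+1}=D_jL_j .$$
Let $Z_j$ be the stack of the $w_\omega F_\omega$ over $\omega\in\{0,1\}^j$, so that $Z_{j+1}=kZ_j'L_j$. All these matrices are represented by circuits and are never written down. The first candidate is
$$Y_1=\frac1k\sum_{j<J}D_jZ_j'^\top Z_j'D_j .$$

**Preprocessing.** Let $F^{(j)}$ be $2^{-j/2}$ times the stack of those $F_\omega$ with $\omega\in\{0,1\}^j$ and $|\omega|\le J/100$. With $\chi_1$ the $(4\theta,5\theta,1000^{-J})$-filter, put
$$\Phi=F^{(J)}\chi_1(H_J)/2,\qquad\kappa=100^J,\qquad E=I-(I-\Phi^\top\Phi)^\kappa .$$
Form a landmark set $S\subseteq V$ by including each vertex independently with probability $p=s^{-1.9}$. Use Lem. 11 below to search for $z\in\{\pm1\}^S$ with $\|Ez\|$ large, where $z$ is extended by zero to $V$. Store $S$ and $z$.

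**Query procedure.** Let $K=\chi_2(H_J)$, where $\chi_2$ is the $(3\theta,4\theta,1/s)$-filter. The second candidate is $Y_2=\psi\psi^\top$, where
$$y=\operatorname{clip}\Big(\frac{2K^2z}{c_1p}\Big),\qquad\psi=2^{-\deg\chi_3}D_J\,\chi_3(H_J)\,y .$$
Here clip truncates each coordinate to $[-1,1]$. The constant $c_1$ and the constant-degree filter $\chi_3$ are fixed in Lem. 12. An entry of $\psi$ depends only on a ball of radius $O(\log s)$.

The oracle estimates $\langle H,Y_1\rangle$ and $\langle H,Y_2\rangle$. It returns a constant multiple of the better candidate, or zero if both estimates are small.

### 3.2 Main Technical Contribution

The core of the proof is the analysis of damping. A *column encoding* of $Z$ is an encoding of the map $e_u\mapsto e_u\otimes Ze_u$. The first lemma says that a round costs little more than its amplification factor $k$.

**Lemma 6.** *For $j\le J$, at cost $\lesssim k^jT$, the matrix $H_j$ is sampled, the matrices $D_j$, $\bigoplus_{\omega\in\{0,1\}^j}F_\omega$ and $F^{(j)}$ are encoded, and $Z_j$ and $Z_j'$ have column encodings. The matrix $Y_1$ is estimated at cost $\lesssim sT$.*

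The second lemma says that a round shrinks the dimension bound for the top eigenspace by a factor of almost $k^2$. The gap between $k$ and $k^2$ is the source of the speedup.

**Lemma 7.** *The columns of $F^{(j)}$ have norm at most $b^jk^{J/100-j}$, and*
$$H_J\preceq\theta+2^{-J}+64^JF^{(J)\top}F^{(J)}.$$
*Consequently, the number of eigenvalues of $H_J$ above $3\theta$ is $\lesssim Ns^{-1.98}$.*

The third lemma says that damping either finds a useful solution or does little harm.

**Lemma 8.** *The matrix $Y_1$ is positive semidefinite with diagonal at most one. Either $\langle H,Y_1\rangle\ge\theta^2N/(8k^3)$ or $\operatorname{SDP}(H_J)\ge\operatorname{SDP}(H)-2\theta N$.*

## 4 Conclusion

Quantum algorithms can attain the basic SDP ratio of every CSP in time polynomially smaller than the input size. Our exponent deteriorates quickly as $\epsilon\to0$, because each round of the outer loop queries the oracles built before it. It would be interesting to know whether one exponent below one works for every $\epsilon$, and whether QRAM can be avoided.

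## References

- [ACL11] A. Ambainis, A. Childs, Y.-K. Liu. Quantum property testing for bounded-degree graphs. RANDOM 2011.
- [AdW20] S. Apers, R. de Wolf. Quantum speedup for graph sparsification, cut approximation and Laplacian solving. FOCS 2020.
- [AK07] S. Arora, S. Kale. A combinatorial, primal-dual approach to semidefinite programs. STOC 2007.
- [Amb12] A. Ambainis. Variable time amplitude amplification and quantum algorithms for linear algebra problems. STACS 2012.
- [BDV18] A. Bhaskara, S. Daruki, S. Venkatasubramanian. Sublinear algorithms for MAXCUT and correlation clustering. ICALP 2018.
- [BFK22] F. Brandão, D. Stilck França, R. Kueng. Faster quantum and classical SDP approximations for quadratic binary optimization. Quantum, 2022.
- [CGW25] Y. Chen, A. Gilyén, R. de Wolf. A quantum speed-up for approximating the top eigenvectors of a matrix. SODA 2025.
- [FR26] Y. Fei, R. Rubinfeld. Testing bipartiteness in logarithmic rounds. arXiv:2606.13583.
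- [GG81] O. Gabber, Z. Galil. Explicit constructions of linear-sized superconcentrators. JCSS, 1981.
- [GKL+21] G. Gluch, M. Kapralov, S. Lattanzi, A. Mousavifar, C. Sohler. Spectral clustering oracles in sublinear time. SODA 2021.
- [GR99] O. Goldreich, D. Ron. A sublinear bipartiteness tester for bounded degree graphs. Combinatorica, 1999.
- [GSLW19] A. Gilyén, Y. Su, G. H. Low, N. Wiebe. Quantum singular value transformation and beyond. STOC 2019.
- [GW95] M. Goemans, D. Williamson. Improved approximation algorithms for maximum cut and satisfiability problems using semidefinite programming. JACM, 1995.
- [Nes98] Y. Nesterov. Semidefinite relaxation and nonconvex quadratic optimization. Optim. Methods Softw., 1998.
- [NP22] S. Neumann, P. Peng. Sublinear-time clustering oracle for signed graphs. ICML 2022.
- [OAI26] OpenAI. The Unique Games Theorem. Preprint, 2026.
- [PY91] C. Papadimitriou, M. Yannakakis. Optimization, approximation, and complexity classes. JCSS, 1991.
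- [PY23] P. Peng, Y. Yoshida. Sublinear-time algorithms for Max Cut, Max E2Lin(q), and Unique Label Cover on expanders. SODA 2023.
- [Rag08] P. Raghavendra. Optimal algorithms and inapproximability results for every CSP? STOC 2008.
- [RS09] P. Raghavendra, D. Steurer. How to round any CSP. FOCS 2009.
- [RV07] M. Rudelson, R. Vershynin. Sampling from large matrices. JACM, 2007.
- [Ste10] D. Steurer. Fast SDP algorithms for constraint satisfaction problems. SODA 2010.
- [Tre12] L. Trevisan. Max Cut and the smallest eigenvalue. SIAM J. Comput., 2012.
- [Tro12] J. Tropp. User-friendly tail bounds for sums of random matrices. Found. Comput. Math., 2012.
- [YFL+25] H. Yuan, D. Stilck França, I. Luchnikov, E. Tiunov, T. Haug, L. Aolita. Exponential speed-ups for structured Goemans–Williamson relaxations via quantum Gibbs states and Pauli sparsity. arXiv:2510.08292.
- [Yos11] Y. Yoshida. Optimal constant-time approximation algorithms and (unconditional) inapproximability results for every bounded-degree CSP. STOC 2011.
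- [Yos26a] Y. Yoshida. Tolerant testing for bipartiteness and Unique Games. arXiv:2605.17760.
- [Yos26b] Y. Yoshida. Bounded-width CSPs are testable with sublinear queries in the bounded-degree model. arXiv:2612.05371.

## A Overview of the Appendix

- Appendix B explains the rest of the analysis and states the remaining lemmas.
- Appendix C proves the lemmas and then the main results.

## B Analysis Overview

**Intuition.** After damping, the top eigenspace has dimension about $N/s^2$, so slightly more than $N/s^2$ landmarks represent it faithfully. Multiplying a vector by the landmark matrix takes about one quantum run per landmark. A direct implementation costs about $s^2$ per run, which saves nothing. Amplifying once at depth $J/2$ and again at depth $J$ reduces this to about $s^{3/2}$.

**Landmarks.** We need two standard sampling estimates. The second is in the style of [RV07].

**Lemma 9.** *Let $A$ have columns indexed by $V$, each of norm at most $\alpha$, and let $\|A\|\le1$.*

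1. *Let $U$ be the set of vertices within distance $\rho\ge0$ of $S$. With probability $1-o(1)$, we have $\|A1_U\|^2\le6d^\rho(p+\alpha^2\log N)$.*
2. *$\mathbb E\sup_{\|g\|\le1}\big|\,p^{-1}\|1_SA^\top g\|_1-\|A^\top g\|_1\big|\le4\|A\|_F/\sqrt p$.*

**Lemma 10.** *The columns of $E$ have norm $\lesssim s^{-0.99}$. With probability $1-o(1)$, we have $pN/2\le|S|\le2pN$, and a matrix within $1/N$ of $E1_S/(6\sqrt p)$ is encoded at cost $\lesssim s^{1.46}T$.*

**Finding and decoding signs.**

**Lemma 11.** *Fix $\beta\in(0,1]$. Let $C\succeq0$ be an $M\times M$ matrix encoded at cost $T_C$, and suppose some sign vector $x$ has $x^\top Cx\ge\beta M$. In time $\tilde O(MT_C)$ and with probability $1-o(1)$, one can find a sign vector $z$ with $z^\top Cz\ge\beta^2M/200$.*

**Lemma 12.** *For every constant $c_0>0$ there are $c_1$ and $\chi_3$, depending only on $c_0$ and $\theta$, such that with probability $1-o(1)$ over $S$:*

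1. *If $\operatorname{SDP}(H_J)\ge8\theta N$, then some $z\in\{\pm1\}^S$ has $\|Ez\|\ge\theta p\sqrt N/3$.*
2. *Every $z\in\{\pm1\}^S$ with $\|Ez\|\ge c_0p\sqrt N$ gives $\langle H,Y_2\rangle=\Omega_{c_0,\theta}(N)$.*

*For all $S$ and $z$, the matrix $Y_2$ has diagonal at most one and is estimated at cost $s^{O(1)}T$.*

**From CSPs to sparse matrices.** Finally, we replace the constraints of the basic SDP by smooth local penalties.

**Lemma 13.** *For all $\Lambda$ and $\epsilon>0$ there are constants $d,\Gamma\ge1$ with the following property. Every instance defines a pattern on $N=rqm$ vertices and a concave function $\Psi$ on symmetric $N\times N$ matrices such that:*

1. *$\Psi$ is a sum of $O(N)$ locally computable Lipschitz terms, each depending on $O(1)$ pattern entries.*
2. *$\nabla\Psi$ is supported on the pattern. Each of its entries is bounded by $\Gamma$ in absolute value and is a Lipschitz function of $O(1)$ nearby entries. Moreover,*
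$$\Psi(X+\Delta)\ge\Psi(X)+\langle\nabla\Psi(X),\Delta\rangle-\Gamma N\max_{u,v}\Delta_{uv}^2 .$$
3. *Some $X^*\succeq0$ with diagonal at most one has $\Psi(X^*)\ge\operatorname{sdp}(\mathcal I)-\epsilon m$.*
4. *Every $X\succeq0$ has $\Psi(X)\le\operatorname{sdp}^+(\mathcal I)+2\epsilon m$.*

## C Deferred Proofs

Throughout, $N$ is sufficiently large.

### C.1 Proof of Lemma 6

We first record four operations on a column encoding of a matrix $Z$.

(a) It can be multiplied on the left by an encoded matrix. Subconvex combinations and stacks work as they do for encodings.

(b) It can be multiplied on the right by a sampled matrix $A$. Given $u$, prepare a uniform superposition over its $d$ neighbor slots and compute the neighbor $v$ in a scratch register. Multiply the amplitude by $dA_{vu}$, or by zero for an empty slot. This is done by running the sampling circuit, rotating an ancilla according to its output, and reversing the circuit. Apply the column encoding to $v$, erase $v$, and project the slot register onto the uniform state. The result is $e_u\otimes\sum_vA_{vu}Ze_v$.

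(c) The map $e_u\mapsto e_u\otimes Ze_u$ has right singular vectors $e_u$ and singular values $\|Ze_u\|$. Fact 1 applied to $\ell$ therefore encodes $L=\operatorname{diag}(\ell(\|Ze_u\|))$. Applied to the odd polynomial $kx\ell(x)=\sin(k\arcsin x)$, it gives a column encoding of $kZL$. Each uses $O(k)$ calls.

(d) A Hadamard test outputs a sign with mean $\langle Ze_u,Ze_v\rangle$. The control qubit selects $u$ or $v$ as the input, which is erased afterwards. Entries of an encoded diagonal matrix are sampled in the same way.

Let $T_j\ge T$ bound the costs for $D_j$, $\bigoplus_\omega F_\omega$ and the column encoding of $Z_j$. Then $T_0=O(T)$. By (d), $H_j$ is sampled at cost $O(T_j)$. Hence $Q_j$ and $\bigoplus_\omega\Phi_\omega$ are encoded at cost $O(T_j)$.

The polynomials $xh(x^2)$ and $a^{-1/2}x(1-h(x^2))$ are bounded by one on $[-1,1]$. For the second, use $|x|\le\sqrt a$ when $x^2\le a$, and $1-h(x^2)\le1/k\le\sqrt a$ otherwise. Since $\deg h=O(\log k)$, Fact 1 encodes $\bigoplus_\upsilon F'_\upsilon$ at cost $O(T_j\log k)$.

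By (a), (b) and the expansion of a filter into factors $(I\pm H_j)/2$, the matrix $2^{-\deg\chi}Z_jQ_j$ has a column encoding of cost $O(T_j)$. The blocks of $Z_j'$ are
$$\frac{w_\omega}b\,h(\Phi_\omega\Phi_\omega^\top)\Phi_\omega\qquad\text{and}\qquad\frac{w_\omega}{bk\sqrt a}\big(I-h(\Phi_\omega\Phi_\omega^\top)\big)\Phi_\omega.\tag{2}$$
We have $b\ge\sqrt2\cdot2^{\deg\chi}$ and $k\sqrt a\ge1$. So (a) gives a column encoding of $Z_j'$ at cost $O(T_j\log k)$. In particular, its columns have norm at most one and $L_j$ is well defined.

Operation (c) now gives $L_j$ and $Z_{j+1}$. Products with $L_j$ give $D_{j+1}$ and $\bigoplus_\upsilon F_\upsilon$. Thus $T_{j+1}=O(k\log k)\,T_j$, with an implied constant independent of $k$, and $T_j\lesssim k^jT$.

To encode $F^{(j)}$, prepare a uniform superposition of words, apply $\bigoplus_\omega F_\omega$, and reject if $|\omega|>J/100$. To estimate an entry of $Y_1$, use (d) to estimate each of its $J$ terms within $\zeta/J$. ∎

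### C.2 Proof of Lemma 7

The columns of $Z_j$ have norm at most one, so those of $F_\omega$ have norm at most $1/w_\omega$. This proves the first claim.

Let $G_j=\sum_{\omega\in\{0,1\}^j}a^{|\omega|}F_\omega^\top F_\omega$. Since $h^2+(1-h)^2\ge1/2$,
$$G_{j+1}\succeq\tfrac12L_jQ_jG_jQ_jL_j .$$
We claim that $H_j-\theta\preceq32^jG_j$. This holds for $j=0$, as $G_0=I$. If it holds for $j$, then $L_j^2\preceq I$ and (1) give
$$H_{j+1}-\theta\preceq L_j(H_j-\theta)L_j\preceq16\cdot32^jL_jQ_jG_jQ_jL_j\preceq32^{j+1}G_{j+1}.$$

Each $F_\omega$ is a contraction. So the words with $|\omega|>J/100$ contribute at most $32^J2^Ja^{J/100}=2^{-J}$ to $32^JG_J$ in norm. The other words contribute at most $64^JF^{(J)\top}F^{(J)}$. This proves the operator inequality.

Let $v$ be a unit eigenvector of $H_J$ with eigenvalue above $3\theta$. Since $2^{-J}\le\theta$, it satisfies $64^J\|F^{(J)}v\|^2\ge\theta$. An orthonormal family of such vectors therefore has size at most $64^J\|F^{(J)}\|_F^2/\theta\lesssim Ns^{-1.98}$. ∎

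### C.3 Proof of Lemma 8

For $x=\sin\varphi\in[0,1]$ we have $\ell(x)=\frac1k\sum_{|i|\le(k-1)/2}\cos2i\varphi$. Each term satisfies $1-\cos2i\varphi\le2i^2x^2$. The three middle terms sum to $3-4x^2$, which has absolute value at most $3-2x^2$. Hence
$$1-\ell(x)\le k^2x^2/2,\qquad1-\ell(x)^2\ge1-|\ell(x)|\ge2x^2/k.\tag{3}$$
The second inequality gives
$$(Y_1)_{uu}\le\tfrac12\sum_{j<J}\big((D_j)_{uu}^2-(D_{j+1})_{uu}^2\big)\le1 .$$
Clearly $Y_1\succeq0$.

Expand the blocks (2) in singular vectors of $\Phi_\omega$ and write $Z_j'^\top Z_j'=A_j+A_j'$. Here $A_j$ collects the terms of the first blocks whose singular value $\sigma$ has $\sigma^2>a/2$. Both parts are positive semidefinite.

Let $v$ be a unit right singular vector that occurs in $A_j$. Then $v=Q_jF_\omega^\top v'/\sigma$ for a unit vector $v'$. Its squared projection onto the eigenvalues of $H_j$ that are at most $\theta/2$ is therefore at most $(a\theta/16)/\sigma^2\le\theta/8$. It follows that $v^\top H_jv\ge\theta/4$. With $g=\sum_{j<J}\operatorname{tr}A_j$ and $g'=\sum_{j<J}\operatorname{tr}A_j'$, we get
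$$k\langle H,Y_1\rangle=\sum_{j<J}\langle H_j,A_j+A_j'\rangle\ge\theta g/4-g'.\tag{4}$$

Put $t_j=\|Z_j\|_F^2$ and $\eta=2/(ab^2)\le\theta^2/32$. Since $h(\sigma^2)\le1/k$ for $\sigma^2\le a/2$, formula (2) gives
$$\operatorname{tr}A_j'\le\Big(\frac1{b^2k^2}+\frac1{ab^2k^2}\Big)t_j\le\frac{\eta t_j}{k^2}.$$
Hence $t_{j+1}\le k^2\|Z_j'\|_F^2\le k^2\operatorname{tr}A_j+\eta t_j$. Summing and using $t_0=N$ yields $\sum_{j<J}t_j\le2(N+k^2g)$. Therefore
$$g'\le2\eta\,(N/k^2+g).$$

If $g\ge\theta N/k^2$, then $g'\le4\eta g/\theta\le\theta g/8$, and (4) gives the first alternative.

Otherwise, use $|1-xy|\le|1-x|+|1-y|$ for $x,y\in[-1,1]$ together with (3):
$$\sum_u|1-(D_J)_{uu}|\le\frac{k^2}2(g+g')\le\theta N.$$
Every feasible $X$ has entries in $[-1,1]$, and the rows of $H$ have $\ell_1$-norm at most one. Thus $\langle H-H_J,X\rangle\le2\theta N$, which is the second alternative. ∎

### C.4 Proof of Lemma 9

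Let $U_v$ be the ball of radius $\rho$ around $v$, so that $|U_v|\le d^\rho$. Then $A1_UA^\top\preceq\sum_{v\in S}A1_{U_v}A^\top$. This is a sum of independent positive semidefinite matrices on a space of dimension at most $N$. Each has norm at most $R=d^\rho\alpha^2$, and the mean of the sum has norm at most $\mu=pd^\rho$. By the matrix Chernoff bound [Tro12], the norm exceeds any $x\ge6\mu$ with probability at most $N2^{-x/R}$. This proves part 1.

For part 2, symmetrization and the contraction principle each lose a factor of two. With independent random signs $\xi_u$, the expectation is at most
$$\frac4p\,\mathbb E\Big\|\sum_{u\in S}\xi_uAe_u\Big\|\le\frac{4\|A\|_F}{\sqrt p}.\qquad∎$$

### C.5 Proof of Lemma 10

Write $E=\kappa O_1\Phi$, where $O_1=\kappa^{-1}\sum_{i<\kappa}(I-\Phi^\top\Phi)^i\Phi^\top$. By Fact 1 and Lem. 6, $O_1$ is a contraction encoded at cost $\lesssim sT$.

We have $\deg\chi_1=O(J)$, and the columns of $\chi_1(H_J)$ have $\ell_1$-norm at most $2^{\deg\chi_1}\lesssim1$. Lem. 7 now gives the bound on the columns of $E$. By Lem. 9 with $\rho=0$, we may assume $\|E1_S\|^2\le7p$. The bounds on $|S|$ follow from the Chernoff bound.

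Let $\omega\in\{0,1\}^J$ have first half $\omega'$. Unrolling the recursion gives
$$F_\omega=O_\omega F_{\omega'}W_0,\qquad W_0=Q_{J/2}L_{J/2}\cdots Q_{J-1}L_{J-1}.$$
Here $O_\omega$ is a product of $J/2$ matrices of the form $h(\cdot)$ or $a^{-1/2}(I-h(\cdot))$. Thus $F^{(J)}=O_2F^{(J/2)}W_0$, where $O_2$ appends $J/2$ bits in uniform superposition, applies $O_\omega$, and rejects if $|\omega|>J/100$. The matrix $a^{J/4}O_2$ is encoded at cost $\lesssim sT$.

Let $W=W_0\chi_1(H_J)/2$, which is also encoded at cost $\lesssim sT$. Its entries vanish beyond some distance $\rho=O(J)$, with a constant independent of $k$. Let $U$ be the $\rho$-neighborhood of $S$. Then
$$E1_S=\kappa\,O_1O_2\,\big(F^{(J/2)}1_U\big)\,W1_S.\tag{5}$$

Membership in $U$ is tested by exploring a ball, so $F^{(J/2)}1_U$ is encoded at cost $\lesssim s^{1/2}T$. By Lems. 7 and 9, its norm is $\lesssim s^{-0.49}$ with probability $1-o(1)$. Amplify it by Fact 1(3), with error $N^{-10}$ and a factor $\beta$ satisfying $s^{0.49}\lesssim\beta\le s^{0.49}$. The cost is $\lesssim sT$.

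By (5), the matrix $\beta a^{J/4}\kappa^{-1}E1_S$ is now encoded at cost $\lesssim sT$, up to error $N^{-10}$. Amplify it again, by the factor
$$\frac{\kappa}{6\sqrt p\,\beta a^{J/4}}\lesssim s^{0.95-0.49}=s^{0.46}.$$
This is allowed because $\sqrt7/6<1/2$. The total error is below $1/N$. ∎

### C.6 Proof of Lemma 11

We run matrix multiplicative weights, as in [AK07, BFK22]. We compute its iterates by a power method with unbiased tomography, a combination also used in [CGW25].

**Step 1: noisy products.** Given a stored vector $v$ and $\nu\in(0,1)$, we produce a random vector with mean $Cv$ and covariance at most $(\nu/M)\|v\|^2I$, in time $\tilde O(MT_C/\nu)$.

Assume $\|v\|=1$, and pad so that $M$ is a power of two. After $\tilde O(M)$ preprocessing, the state $v$ can be prepared in polylogarithmic time. Let $O$ be a random diagonal sign matrix followed by the Walsh–Hadamard transform, and let $w=OCv$.

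Use a control qubit to superpose the uniform state and the encoded state $w$. Apply a Hadamard gate to the control and measure. The outcome "ancillas zero, sign $\xi$, index $u$" has probability $(M^{-1/2}+\xi w_u)^2/4$. In that case output $\sqrt M\,\xi\,O^\top e_u$, and otherwise output zero.

For every $O$, the mean is $Cv$. The second moment in a unit direction $y$ is
$$\mathbb E_O\sum_u(Oy)_u^2\,\frac{1+Mw_u^2}2\le2,$$
because $\mathbb E\,(Oy)_u^2w_u^2\le3/M^2$. Average $\lceil2M/\nu\rceil$ runs with the same $O$.

**Step 2: Gibbs matrices.** Let $G$ be a multiple of $C$ plus a stored diagonal matrix, with all coefficients $O(\log M)$. Let $\varrho=e^G/\operatorname{tr}e^G$. Put $R=\lceil\log^3M\rceil$ and $A=I+G/(2R)$. Then $A\succeq1/2$, and $A^{2R}$ agrees with $e^G$ up to a factor $1+o(1)$ on each eigenvector.

Start from a standard Gaussian vector $v_0$. Compute $v_{i+1}$ as a noisy version of $Av_i$, using Step 1 with $\nu=1/(R\log^4M)$. Let $m_i=\operatorname{tr}A^{2i}$ and $\varepsilon_i=\mathbb E\|v_i-A^iv_0\|^2$. The errors are martingale differences, so
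$$\varepsilon_j\le\frac\nu M\sum_{i<j}(m_i+\varepsilon_i)\,m_{j-1-i}.$$
Chebyshev's sum inequality gives $m_im_{j-1-i}\le Mm_{j-1}\le4Mm_j$. By induction, $\varepsilon_j\le8R\nu m_j\le m_j$ for all $j\le R$.

Average $v_Rv_R^\top$ over $\lceil\log^2M\rceil$ independent runs, and normalize to trace one to get $\hat\varrho$. Consider first the same average for the exact Gaussian vectors $A^Rv_0$. By Bernstein's inequality, its inner products with $C$ and with all $e_ue_u^\top$ are within a factor $1+o(1)$ of their means, except with probability $O(1/M)$. By Markov's inequality and Cauchy–Schwarz, the noise changes the average by $o(m_R)$ in trace norm, except with probability $O(1/\log^2M)$. Outside these events,
$$\|\operatorname{diag}(\hat\varrho-\varrho)\|_1=o(1),\qquad|\langle C,\hat\varrho-\varrho\rangle|=o(1).\tag{6}$$

**Step 3: multiplicative weights.** Let $\eta=\beta/64$. For $t=1,\dots,t_0$, let $\varrho_t$ be the trace-one matrix proportional to $\exp(\eta\sum_{i<t}G_i)$, and compute $\hat\varrho_t$. Let $\Pi_t$ project onto the coordinates with $(\hat\varrho_t)_{uu}>8/(\beta M)$, and set $G_t=C-2\Pi_t$.

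There are at most $\beta M/8$ such coordinates, so $x^\top G_tx\ge3\beta M/4$. Since $\|G_t\|\le2$, the regret bound of [AK07] gives
$$\frac1{t_0}\sum_t\langle G_t,\varrho_t\rangle\ge\frac{3\beta}4-4\eta-\frac{\ln M}{\eta t_0}\ge\frac{5\beta}8$$
for some $t_0=O(\log M)$. With probability $1-o(1)$, (6) holds in every round. Then some $t$ has $\langle G_t,\hat\varrho_t\rangle\ge\beta/2$.

We have $C\preceq2(I-\Pi_t)C(I-\Pi_t)+2\Pi_t$. Hence $X_t=\frac{\beta M}8(I-\Pi_t)\hat\varrho_t(I-\Pi_t)$ satisfies $\langle C,X_t\rangle\ge\beta^2M/32$ and has diagonal at most one. Raising its diagonal to one does not decrease this value.

By Nesterov's bound and $z^\top Cz\le M$, Gaussian rounding gives $z^\top Cz\ge\beta^2M/100$ with probability $\Omega(\beta^2)$. A rounding takes time $\tilde O(M)$, because the covariance is a diagonal matrix plus a stored matrix of polylogarithmic rank. Round $\lceil\log M\rceil$ times for every $t$, evaluate the candidates by Step 1, and return the best. ∎

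### C.7 Proof of Lemma 12

Let $P$ project onto the eigenvalues of $H_J$ that are at most $4\theta$. From $E=\kappa O_1\Phi$ we get $\|EP\|\le10^{-J}$. Hence
$$\|E(I-K)\|\le10^{-J}+1/s=o(1).$$
By Lems. 7 and 10, each $A\in\{E,\,K,\,E(I-K)\}$ has $\|A\|_F^2\lesssim Ns^{-1.98}$. By Lem. 9, with probability $1-o(1)$ these three matrices satisfy
$$p^{-1}\|1_SA^\top g\|_1=\|A^\top g\|_1\pm o(\sqrt N)\|g\|\quad\text{for all }g.\tag{7}$$
Maximizing over unit vectors $g$ gives
$$\max_{z\in\{\pm1\}^S}\|Az\|/p=\max_{x\in\{\pm1\}^V}\|Ax\|\pm o(\sqrt N).\tag{8}$$

**Part 1.** Lem. 7 and (1) give $H_J-5\theta\preceq16\cdot64^J\Phi^\top\Phi$. Let $\Pi$ project onto the eigenvalues of $\Phi^\top\Phi$ that are at least $1/\kappa$. Then $\Pi\preceq4E^2$. On $\ker\Pi$, the Rayleigh quotient of $H_J$ is at most $5\theta+16(0.64)^J\le6\theta$. For every $x$, therefore,
$$x^\top H_Jx\le6\theta\|x\|^2+2\|\Pi x\|\|x\|\le7\theta\|x\|^2+\tfrac4\theta\|Ex\|^2 .$$
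So an optimal $X$ for $\operatorname{SDP}(H_J)$ has $\langle E^2,X\rangle\ge\theta^2N/4$. Raise its diagonal to one and apply Nesterov's bound. This gives a sign vector $x$ with $\|Ex\|\ge0.39\,\theta\sqrt N$. Now apply (8).

**Part 2.** Let $\phi=Kz/p$. By (8), $\|E(I-K)z\|/p=o(\sqrt N)$. Hence $\|\phi\|\ge\|E\phi\|\ge c_0\sqrt N/2$. By (7),
$$\|\phi\|^2=\langle z,K\phi\rangle/p\le\|K\phi\|_1+o(\sqrt N)\|\phi\|.$$
Since $\|K\phi\|_1\le\sqrt N\|\phi\|$, we get $\|\phi\|\le2\sqrt N$. We also get $\|K\phi\|_1\ge c_1N$ for $c_1=c_0^2/8$.

The vector $y=\operatorname{clip}(2K\phi/c_1)$ satisfies $y_u(K\phi)_u\ge|(K\phi)_u|-c_1/2$. Thus $\langle Ky,\phi\rangle\ge c_1N/2$, and so $\|Ky\|\ge c_1\sqrt N/4$. The squared projection of $y$ onto the eigenvalues of $H_J$ above $3\theta$ is then at least $\|Ky\|^2-N/s^2\ge c_2N$, where $c_2=c_1^2/32$.

Let $\chi_3$ be the $(0,3\theta,\sqrt{\theta c_2}/2)$-filter. Eigenvalues in $[0,3\theta]$ contribute nonnegatively, so
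$$4^{\deg\chi_3}\langle H,Y_2\rangle=y^\top\chi_3(H_J)H_J\chi_3(H_J)y\ge\tfrac34\theta c_2N-\tfrac14\theta c_2N=\tfrac12\theta c_2N.$$

**Access.** The matrices $(I\pm H_J)/2$ and $D_J$ are contractions in $\ell_\infty$, so $\|\psi\|_\infty\le1$. The polynomial $\chi_2^2$ has degree $O(\log s)$ and coefficients of size $s^{O(1)}$. To compute $\psi_u$ to constant accuracy, it therefore suffices to know $z$, $H_J$ and $D_J$ to accuracy $s^{-O(1)}$ on a ball with $s^{O(1)}$ vertices. By Lem. 6, repeated sampling achieves this at cost $s^{O(1)}T$. ∎

### C.8 Proof of Lemma 13

As in [PY91], we join the occurrences of each variable by an expander. For $t$ occurrences, take the Gabber–Galil graph [GG81] on $\lceil\sqrt t\rceil^2$ vertices and identify its vertices modulo $t$. The result has bounded degree and efficiently computable neighbors. For an absolute constant $c_3\ge1$, any vectors $v_1,\dots,v_t$ with mean $\bar v$ satisfy
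$$\sum_o\|v_o-\bar v\|^2\le c_3\sum_{\text{edges }oo'}\|v_o-v_{o'}\|^2.\tag{9}$$

Let $V$ consist of all pairs of an occurrence and a value. Let $V_e$ be the $rq$ pairs belonging to constraint $e$. Let $\mathcal E$ contain one copy of each expander for each value. The pattern consists of $\mathcal E$ and a clique on each $V_e$.

Let $\operatorname{Mom}(\mu)$ be the matrix of the probabilities $\mu(x_i=c,x_j=c')$. For a small constant $\xi\in(0,1)$ and $\lambda=c_3/\xi^2$, define
$$g_e(A)=\max_\mu\big\{\mathbb E_\mu P_e-\lambda\|A-\operatorname{Mom}(\mu)\|_F\big\},$$
$$\Psi_0(X)=\sum_eg_e(X[V_e])-\lambda\sum_{uv\in\mathcal E}(X_{uu}+X_{vv}-2X_{uv}).$$
Each $g_e$ is concave and $\lambda$-Lipschitz. Convolve it with a Gaussian of small constant variance. This changes it by at most $\epsilon$, preserves both properties, and makes its gradient Lipschitz. Let $\Psi$ be $\Psi_0$ with these smoothed terms.

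There are only $|\Lambda|$ such functions. We need them and their gradients only to constant accuracy on bounded sets, so they can be tabulated. Parts 1 and 2 follow. For part 3, give each occurrence the vectors of its variable in an optimal SDP solution.

For part 4, write $X$ as a Gram matrix. Let $\bar v_{i,c}$ be the mean vector over the occurrences of $i$, and let $\mu_e$ attain $g_e(X[V_e])$. Call $e$ *good* if

- each of its vectors is within $\xi$ of the corresponding mean, and
- $\|X[V_e]-\operatorname{Mom}(\mu_e)\|_F\le\xi$.

Always $g_e\le1$. By (9), the expander penalty is at least the number of constraints that fail the first condition. A constraint that fails the second has $g_e\le0$. Thus
$$\Psi_0(X)\le\sum_{e\text{ good}}\mathbb E_{\mu_e}P_e .$$
On good constraints, the inner products of the $\bar v_{i,c}$ match $\operatorname{Mom}(\mu_e)$ within $O(\xi)$. We now repair this into an exact SDP solution for the good constraints. This is the robustness property of [RS09], and we include an argument.

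For each variable $i$ in a good constraint, let $\pi_i$ be its marginal in one such constraint. Put $u_{i,c}=\bar v_{i,c}-\pi_i(c)\sum_{c'}\bar v_{i,c'}$. Then $\sum_cu_{i,c}=0$. Within $O(\xi)$, the inner products of these vectors are the covariances of the corresponding indicators under each good $\mu_e$.

Let $\mu_e'$ and $\pi_i'$ result from resampling each variable uniformly, independently with probability $\gamma=\epsilon/(2r)$. The covariance matrix $\Sigma(\pi)=\operatorname{diag}\pi-\pi\pi^\top$ is concave in $\pi$, so
$$\Sigma(\pi_i')\succeq(1-\gamma)^2\Sigma(\pi_i)+\gamma\,\Sigma(\text{uniform}).$$
For small $\xi$, the matrix $\Sigma(\pi_i')-(1-\gamma)^2\operatorname{Gram}(u_{i,\cdot})$ is therefore positive semidefinite. It also annihilates the all-ones vector. Realize it as the Gram matrix of vectors $u'_{i,c}$ in new coordinates private to $i$. With a new orthogonal unit vector $v_0$, set
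$$v_{i,c}=\pi_i'(c)v_0+(1-\gamma)u_{i,c}+u'_{i,c}.$$

For each $i$, these vectors sum to $v_0$ and have Gram matrix $\operatorname{diag}\pi_i'$. For $i\ne j$ in a good constraint $e$, the table $\langle v_{i,c},v_{j,c'}\rangle$ has marginals $\pi_i'$ and $\pi_j'$. It is within $O(\xi)$ of the pair marginal of $\mu_e'$.

These tables consistently prescribe all Fourier coefficients of degree at most two on $[q]^r$. Overwrite those coefficients of $\mu_e'$. Each probability changes by $O(\xi)$ and was at least $(\gamma/q)^r$, so the result is a distribution when $\xi$ is small. We obtain a feasible solution that loses at most $r\gamma+O(\xi)\le\epsilon$ per constraint. Hence $\Psi_0(X)\le\operatorname{sdp}^+(\mathcal I)+\epsilon m$. ∎

### C.9 Proof of Theorem 5

**Correctness.** Let $R$ be the matrix encoded in Lem. 10, restricted to the columns in $S$. Run Lem. 11 on $C=R^\top R$ with $\beta=\theta^2/700$ to obtain $z$.

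Suppose $\operatorname{SDP}(H)\ge10\theta N$. By Lem. 8, either $\langle H,Y_1\rangle=\Omega(N)$ or $\operatorname{SDP}(H_J)\ge8\theta N$. In the second case, Lem. 12(1) and $|S|\le2pN$ verify the hypothesis of Lem. 11. Its output then has $\|Ez\|\ge c_0p\sqrt N$ for some $c_0=c_0(\theta)>0$, and Lem. 12(2) gives $\langle H,Y_2\rangle=\Omega(N)$. In both cases some candidate has value at least $\epsilon_0N$, where $\epsilon_0\in(0,1)$ depends only on $d$ and $\epsilon$.

Estimate both values within $\epsilon_0N/4$ by sampling $O(\log N)$ pattern entries. If the estimate for some $Y_i$ is at least $3\epsilon_0N/4$, return $Y=BY_i$ with $B=2/\epsilon_0$. Then $\langle H,Y\rangle\ge N\ge\operatorname{SDP}(H)$. Otherwise $\operatorname{SDP}(H)<10\theta N=\epsilon N$, and we return $Y=0$.

**Running time.** Sampling $S$ and finding $z$ take time
$$\tilde O(pN\cdot s^{1.47}T)=\tilde O(Ns^{-0.43}T)=O(N^{1-\delta/3}T).$$
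Computing the rotation angles and testing the candidates take time $s^{O(1)}T$, which is smaller when $\delta_0$ is small enough. By Lems. 6 and 12, $Y$ is estimated at cost $s^{O(1)}T\le N^{c\delta}T$. ∎

### C.10 Proof of Theorem 3

We maximize the function $\Psi$ of Lem. 13 by the Frank–Wolfe method. Let $B,c,\delta_0$ come from Thm. 5 with accuracy $\epsilon/(d\Gamma)$. Decrease $\delta_0$ so that $c\delta_0\le1/4$, and put $\eta=\epsilon/(4\Gamma B^2)$.

Start with $X_1=0$. In round $t$, consider the circuit that estimates an entry of $\nabla\Psi(X_t)/\Gamma$ and clips the result to $[-1,1]$. Run it on the sorted pair $\{u,v\}$, and define $d\,(H^t)_{uv}$ to be its exact mean. Then $H^t$ is sampled in the sense of Def. 2. With a sufficiently small constant estimation error, $d\Gamma H^t$ is entrywise within $\epsilon/(2dB)$ of $\nabla\Psi(X_t)$. Apply Thm. 5 to $H^t$ to get $Y^t$, and set
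$$X_{t+1}=(1-\eta)X_t+\eta Y^t.$$

**Correctness.** All $X_t$ are positive semidefinite with entries bounded by $B$. Thm. 5 and the choice of accuracy give $\langle\nabla\Psi(X_t),Y^t-X^*\rangle\ge-2\epsilon N$. Let $\Delta_t=\Psi(X^*)-\Psi(X_t)$. Concavity and Lem. 13(2) imply
$$\Delta_{t+1}\le(1-\eta)\Delta_t+2\eta\epsilon N+4\Gamma B^2\eta^2N=(1-\eta)\Delta_t+3\eta\epsilon N.$$
Also $\Delta_1\le d\Gamma N$. After a constant number $t_0$ of rounds, the gap is at most $4\epsilon N$.

Estimate the final value of $\Psi$ within $\epsilon N$ by sampling its terms. By Lem. 13(3) and (4), the result lies in the required interval after rescaling $\epsilon$. All steps succeed with probability $1-o(1)$. Instances of bounded size are solved directly.

**Running time.** The number $t_0$ does not depend on the exponents used in Thm. 5. We may therefore use $\delta_t=\delta_0(12c+1)^{t-t_0}$ in round $t$. The cost $T_t$ of sampling $H^t$ satisfies $T_1=\tilde O(1)$ and $T_{t+1}=O(N^{c\delta_t}T_t)$.

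Since $c\sum_{1\le i<t}\delta_i\le\delta_t/12$, we have $T_t=\tilde O(N^{\delta_t/12})$. Round $t$ thus takes time $\tilde O(N^{1-\delta_t/4})$, and the final estimate takes time $\tilde O(\sqrt N)$. The theorem holds with $\delta=\delta_1/5$. ∎

### C.11 Proof of Corollary 4

Let $\delta$ come from Thm. 3, and let $\Delta=2m/n$ be the average degree. If $\Delta\le n^{\delta/2}$, then Thm. 3 takes time $O(n^{1-\delta/2})$. So assume $\Delta>n^{\delta/2}$.

We use the core-set theorem of [BDV18], stated here without their normalization by $\Delta^2$. For an absolute constant $C$, put each vertex $v$ in a set $S$ independently with probability
$$p_v=\min\{1,\ C\epsilon^{-4}\log n\cdot\max(\deg v,\epsilon\Delta)/\Delta^2\}.$$
Give each edge $uv$ inside $S$ the weight $1/(p_up_v)$. Then, with probability $1-o(1)$, we have $|S|=\tilde O(n/\Delta)$, and the weighted graph has the original Max-Cut value up to a factor $1\pm\epsilon$.

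To sample $S$, mark each vertex with probability $\log^3n/\Delta$ and each arc with probability $\log^3n/\Delta^2$. A vertex is a candidate if it or one of its outgoing arcs is marked. This has a computable probability $p_v'\ge p_v-n^{-3}$. Keep a candidate with probability $\min(1,p_v/p_v')$. This takes time $\tilde O(n/\Delta)$ and gives the required distribution up to $o(1)$ in total variation.

Let $W$ be the total edge weight inside $S$, and let $Z=\sum_{u\in S}\deg u/p_u$. With probability $1-o(1)$, we have $W\ge m/3$ by the core-set theorem and $Z\le m\log n$ by Markov's inequality.

Choose $u\in S$ with probability $\deg u/(p_uZ)$, and then a uniform neighbor $v$. If $v\in S$, accept with probability $1/(\Delta p_v)\le1$. An accepted edge is distributed in proportion to its weight. The acceptance probability is $2W/(Z\Delta)=\tilde\Omega(1/\Delta)$. Amplitude amplification therefore produces such an edge in time $\tilde O(\sqrt\Delta)$, and amplitude estimation finds $W$ within a factor $1\pm\epsilon$ in the same time.

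Draw $O((|S|+\log n)/\epsilon^2)$ edges. By Hoeffding's inequality and a union bound, they preserve the weight fraction of every cut of $S$ within $\epsilon$. Apply Thm. 3 to this stored multigraph, and multiply the resulting cut fraction by the estimate of $W$. The ratio is $\alpha_{\rm GW}-O(\epsilon)$, and the total time is $\tilde O(n/\sqrt\Delta)=\tilde O(n^{1-\delta/4})$. Rescaling $\epsilon$ and $\delta$ completes the proof. ∎
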